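\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\title{Generic Cantor spectrum for two-dimensional quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for a generic frequency $\alpha\in\T^2$ and a generic continuous function $f$ on the circle, the Schr\"odinger operator on $\Z^2$ with potential $f(\theta+n_1\alpha_1+n_2\alpha_2)$ has Cantor spectrum. No separability, monotonicity or large coupling is assumed. We also prove that for a generic frequency and a generic continuous sampling function on the circle or on the two-torus, the density of states is singular.
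\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the operators
\begin{equation}\label{H}
(H_v\psi)(n)=\sum_{|m-n|_1=1}\psi(m)+v(n)\psi(n)
\end{equation}
on $\ell^2(\Z^2)$, where the real potential $v$ is quasi-periodic with one phase or with two:
\begin{align}
v(n)&=f(\theta+n\cdot\alpha), && f\in C(\T),\label{one}\\
v(n)&=V(\theta_1+n_1\alpha_1,\theta_2+n_2\alpha_2), && V\in C(\T^2).\label{two}
\end{align}
Here $\T=\R/\Z$, $\alpha\in\T^2$ and $n\cdot\alpha=n_1\alpha_1+n_2\alpha_2$. We call $\alpha$ \emph{irrational} if $1,\alpha_1,\alpha_2$ are rationally independent, and a property \emph{generic} if it holds on a residual set. We write $\Sigma(\alpha,f)$ for the union over $\theta$ of the spectra in the case \eqref{one}. For irrational $\alpha$ all these spectra coincide. The question we address is whether Cantor spectrum is exceptional or typical in dimension two.

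\subsection{Generic spectra of 1D Schr\"odinger operators}

In dimension one, Cantor spectrum is typical. It holds for the almost Mathieu operator at every irrational frequency and nonzero coupling \cite{AJ}. Avila, Bochi and Damanik \cite{ABD} proved it for every irrational frequency and a generic continuous sampling function. Generic continuous sampling functions also have no absolutely continuous spectrum \cite{AD}, and their density of states is singular \cite{ADZ}. These proofs depend on $\mathrm{SL}(2,\R)$ transfer matrices, which are not available on $\Z^2$.

\subsection{Cantor spectrum of 2D Schr\"odinger operators}

In higher dimensions the spectral bands overlap, and most known results say that gaps are absent. Examples are the Bethe--Sommerfeld theorem \cite{Par}, its discrete analogues \cite{EF,HJ}, its quasi-periodic version \cite{KaPS}, and Takase's theorem on weak separable potentials \cite{T}.

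Cantor spectrum has been found in three special situations. Damanik, Fillman and Gorodetski \cite{DFG} constructed separable limit-periodic examples. Helffer, Liu, Qu and Zhou \cite{HLQZ} gave the first quasi-periodic example: the critical separable cosine potential of the form \eqref{two}, for a dense set of frequencies of positive Hausdorff dimension. In both papers the spectrum is a sum of thin one-dimensional spectra, so the argument is lost once the potential ceases to be separable. Recently Kachkovskiy, Parnovski and Shterenberg \cite{KPS} proved generic Cantor spectrum for one-phase potentials of sawtooth type. Their sampling functions are monotone and discontinuous, the frequency is Diophantine, and the coupling is large.

Our main result is that for the model \eqref{one} no special structure is needed.

\begin{thm}\label{main}
For generic $(\alpha,f)\in\T^2\times C(\T)$, the spectrum $\Sigma(\alpha,f)$ is a Cantor set.
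\end{thm}

\begin{rem}\rm
Some comments on the scope of Theorem \ref{main} are in order.
\begin{enumerate}
\item To our knowledge, this is the first genericity theorem for Cantor spectrum in a full space of continuous sampling functions for a quasi-periodic operator in dimension greater than one.
\item By the Kuratowski--Ulam theorem, for generic $\alpha$ the conclusion holds for generic $f$. Since $f\mapsto\lambda f$ is a homeomorphism, it holds simultaneously for $\lambda f$ with every rational $\lambda\ne0$. This includes arbitrarily weak coupling.
\item Taking $V(\theta)=f(\theta_1+\theta_2)$, we obtain non-separable continuous potentials of the form \eqref{two} with Cantor spectrum, for a residual set of frequencies.
\item The proof uses very good rational approximations of $\alpha$, and perturbations that are small only in $C^0$. It says nothing about Diophantine frequencies, smooth sampling functions, the Lebesgue measure of the spectrum, or dimensions $d\ge3$. We also do not prove Cantor spectrum for generic $V\in C(\T^2)$.
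\end{enumerate}
\end{rem}

\subsection{Singularity of the density of states}

The density of states is the average over $\theta$ of the spectral measure of $\delta_0$. For this measure we can treat both models. The following is a two-dimensional counterpart, for generic frequency, of the results of \cite{AD,ADZ}.

\begin{thm}\label{dos}
For generic $(\alpha,f)\in\T^2\times C(\T)$ in \eqref{one}, and for generic $(\alpha,V)\in\T^2\times C(\T^2)$ in \eqref{two}, the density of states is singular with respect to Lebesgue measure. In particular, there is no absolutely continuous spectrum for almost every $\theta$.
\end{thm}

\subsection{Ideas of the proof}

We open a gap first for a periodic potential, then for a step function, and finally for a continuous function. Norms of potentials are sup norms, and \emph{periodic} means invariant under $p\Z^2$ for some $p$.

\subsubsection{Periodic potentials}

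\begin{thm}\label{per}
For every periodic $v$ and all $\eps,\eta>0$ there is a periodic $A$ with $\|A-v\|\le\eps$ and $|\sigma(H_A)|<\eta$.
\end{thm}

Viewed with a large period, $v$ has narrow bands. Crossings of Hermitian eigenvalues have codimension three \cite{vNW} and the quasi-momentum has two components, so one expects that a small perturbation removes all band crossings. We prove that a perturbation of the potential suffices.

We then add a slowly varying potential with two scales. In the slower direction it creates a barrier for each band. In the faster direction it is locally linear and confines by the Wannier--Stark effect. The decoupling of bands is the adiabatic theory of Nenciu \cite{N} and of Panati, Spohn and Teufel \cite{PST}. Flat Wannier--Stark bands for unbounded linear potentials are known in physics \cite{MCMFA}.

\subsubsection{Step functions}

Let $\alpha$ be irrational. Doubling each point of the orbit $\{n\cdot\alpha\}\subset\T$ produces a Cantor set $X_\alpha$ with a free minimal action $T^n$ of $\Z^2$ and a factor map $\pi:X_\alpha\to\T$. An \emph{$\alpha$-step function} is a locally constant function $g$ on $X_\alpha$. Equivalently, it is a step function on $\T$ with finitely many jumps, all on this orbit. The spectrum $\Sigma(\alpha,g)$ associated with the potential $g(T^nx)$ does not depend on $x$. We write $\|g-f\|$ for $\sup|g-f\circ\pi|$.

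\begin{thm}\label{step}
Let $f\in C(\T)$ and $\eps>0$. Let $\mathcal U\subset\T^2$ be a nonempty open set and $I$ an open interval. There are an irrational $\alpha\in\mathcal U$ and an $\alpha$-step function $g$ such that $\|g-f\|\le4\eps$ and $I\not\subset\Sigma(\alpha,g)$.
\end{thm}

When $\alpha$ is close to a rational vector, the potential is nearly periodic on large tiles, and we apply Theorem \ref{per} on each tile. This does not yet give a gap, because waves propagate along the interfaces between tiles and may fill it. We show that the propagating channels of an interface can be closed, two at a time, by arbitrarily small perturbations. The corners of the tiles contribute only isolated eigenvalues.

\subsubsection{Continuous functions}

\begin{thm}\label{smooth}
Let $\alpha$ be irrational, $f\in C(\T)$ and $\eps>0$. Let $g$ be an $\alpha$-step function with $\|g-f\|\le\eps$, and let $I$ be an open interval with $I\not\subset\Sigma(\alpha,g)$. Then there is $\tilde f\in C(\T)$ with $\|\tilde f-f\|\le8\eps$ and $I\not\subset\Sigma(\alpha,\tilde f)$.
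\end{thm}

Interpolating the jumps of $g$ naively may make eigenvalues sweep through the gap. However, all the jumps lie on one orbit, so together they form a single perturbation of finite rank. We show that its spectral shift vanishes. This allows us to join the two one-sided limits by a path along which the gap stays open. The argument is specific to one phase.

\subsection{Outline of the paper}

Section \ref{s2} deduces Theorems \ref{main} and \ref{dos} from Theorems \ref{per}--\ref{smooth}. Theorem \ref{per} is proved in Section \ref{s3}. Section \ref{s4} treats interfaces. Sections \ref{s5} and \ref{s6} contain the proofs of Theorems \ref{step} and \ref{smooth}.

\section{Proofs of Theorems \ref{main} and \ref{dos}}\label{s2}

Let $(v_j)$ be a uniformly bounded sequence of potentials. A \emph{local limit} of $(v_j)$ is a pointwise limit of translates $v_{j_i}(\cdot+n_i)$ with $j_i\to\infty$. We shall use the following standard fact repeatedly.

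\begin{lem}\label{limit}
If $E\notin\sigma(H_v)$ for every local limit $v$ of $(v_j)$, then $E\notin\sigma(H_{v_j})$ for all large $j$.
\end{lem}

\begin{proof}
Suppose that $E\in\sigma(H_{v_j})$ for infinitely many $j$. For these $j$ the operator $(H_{v_j}-E-i/j)^{-1}$ has norm $j$ on $\ell^2$. Its kernel is symmetric, and its rows are summable by the Combes--Thomas estimate. By Schur's test its norm on $\ell^\infty$ is at least $j$.

Hence there are $\psi_j$ with $\|\psi_j\|_\infty=1$ and $\|(H_{v_j}-E)\psi_j\|_\infty\to0$. Translate so that $|\psi_j(0)|\ge1/2$ and pass to a subsequence. This gives a local limit $v$ and a bounded nonzero solution of $H_v\psi=E\psi$. So $E\in\sigma(H_v)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For an open interval $I$ put $\mathcal O_I=\{(\alpha,f):I\not\subset\Sigma(\alpha,f)\}$. If $(\alpha_j,f_j)\to(\alpha,f)$ and the $\theta_j$ are arbitrary, every local limit of the potentials $f_j(\theta_j+n\cdot\alpha_j)$ has the form $f(\theta+n\cdot\alpha)$. So $\mathcal O_I$ is open by Lemma \ref{limit}. It is dense by Theorems \ref{step} and \ref{smooth}.

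Intersect the sets $\mathcal O_I$ over all intervals with rational endpoints, and restrict to irrational $\alpha$. On this residual set the spectrum is compact and nowhere dense. It is the support of the density of states, which has no atoms \cite{DS}. Hence it has no isolated points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dos}]
Write either model as $v(n)=F(S_\alpha^n\theta)$, where $\theta\in\Omega$ and $\Omega=\T$ or $\T^2$. The density of states $\nu_{\alpha,F}$ depends weakly continuously on $(\alpha,F)$, because its moments do. For $\eta\in(0,1)$, let $\mathcal V_\eta$ be the set of pairs such that $\nu_{\alpha,F}(O)>1-\eta$ for some open $O$ with $|O|<\eta$. This set is open. It suffices to prove that it is dense.

Fix $F$ and $\eps>0$. Choose $\delta$ so that $F$ varies by at most $\eps$ over distance $2\delta$. The rational $\alpha^0$ whose orbits are $\delta$-dense in $\Omega$ form a dense set; fix one. Theorem \ref{per} gives a periodic $A$ within $\eps$ of $n\mapsto F(S^n_{\alpha^0}0)$, and an open set $O\supset\sigma(H_A)$ with $|O|<\eta$. Choose a polynomial $q$ such that $q\ge1-\eta/4$ on $\sigma(H_A)$ and $-1\le q\le1_O$ on $[-C,C]$, where $C=4+\|F\|+2\eps$.

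Let $R\gg\deg q$, and let $\alpha$ be irrational and sufficiently close to $\alpha^0$. There is a measurable $t:\Omega\to\Z^2$ such that
$$|F(S_\alpha^n\theta)-A(n+t(\theta))|\le2\eps\qquad\text{for } n\in[0,R)^2 .$$
By the Rokhlin lemma for $\Z^2$ \cite{KW}, there is a set $Y$ whose images $S^n_\alpha Y$, $n\in[0,R)^2$, are disjoint and cover all but $\eta/8$ of $\Omega$. Define $G(S^n_\alpha\theta)=A(n+t(\theta))$ on this tower, for $\theta\in Y$, and $G=F$ elsewhere.

For a set of phases of measure greater than $1-\eta/4$, the potential generated by $G$ agrees with a translate of $A$ within distance $\deg q$ of the origin. Hence $\int q\,d\nu_{\alpha,G}>1-\eta$. This inequality persists when $G$ is approximated in measure by a continuous $\tilde F$ with $\|\tilde F-F\|\le2\eps$. So $(\alpha,\tilde F)\in\mathcal V_\eta$, which proves density.

For a pair in $\bigcap_j\mathcal V_{2^{-j}}$, the measure $\nu_{\alpha,F}$ is carried by a Lebesgue null set. For almost every $\theta$, the same set carries the spectral measures of all the vectors $\delta_n$.
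\end{proof}

\section{Thin spectrum near a periodic potential}\label{s3}

Let $v$ have period $p$ and put $N=p^2$. Writing $n=pm+r$ with $r\in\{0,\dots,p-1\}^2$ identifies $\ell^2(\Z^2)$ with $\ell^2(\Z^2;\C^N)$. Then $H_v$ acts as a Fourier multiplier $H_v(k)$, where $k\in\T^2_*=(\R/2\pi\Z)^2$. This is a Hermitian matrix indexed by the discrete torus $(\Z/p\Z)^2$, and $\overline{H_v(k)}=H_v(-k)$.

Let $E_1(k)\le\dots\le E_N(k)$ be its eigenvalues. After a diagonal change of gauge, its hopping entries become $e^{\pm ik_i/p}$. Therefore
\begin{equation}\label{width}
|E_j(k)-E_j(k')|\le4\pi/p\qquad\text{for all }k,k'.
\end{equation}

\subsection{Removing the band crossings}

For a Hermitian matrix $M$ of size $N\ge3$, consider the semi-algebraic set
$$Z(M)=\{w\in\R^N:\dim\ker(M+\diag w)\ge2\}.$$
We use the elementary dimension theory of semi-algebraic sets \cite{BCR}. In particular, if $\dim Z(M)\ge N-s$, there is a set $S$ of $s$ indices such that the projection of $Z(M)$ forgetting these coordinates has nonempty interior.

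Let $M_S(w)$ be the Schur complement of $M+\diag w$ onto $S$. It is defined for generic values of the coordinates outside $S$, and it has three properties that we need.
\begin{itemize}
\item Its kernel has the same dimension as that of $M+\diag w$, and its inverse is the $S\times S$ block of $G(w)=(M+\diag w)^{-1}$.
\item Its off-diagonal entries are rational functions of the coordinates outside $S$ alone.
\item Letting $w\to\infty$ outside a set $\Gamma\supset S$ has the effect of replacing $M$ by its principal submatrix on $\Gamma$.
\end{itemize}

\begin{lem}\label{codim}
If the graph with edges $\{a,b\}$, where $a\neq b$ and $M_{ab}\ne0$, is connected, then $\dim Z(M)\le N-3$.
\end{lem}

\begin{proof}
Otherwise there is $S=\{a,b\}$ such that the off-diagonal entry of $M_S(w)$ vanishes on an open set, hence identically. Let $\Gamma$ be a shortest path from $a$ to $b$, and let $w\to\infty$ outside $\Gamma$. Up to sign, the entry tends to the product of the entries of $M$ along $\Gamma$, divided by the determinant of the block of interior vertices. This is not zero.
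\end{proof}

\begin{lem}\label{simple}
Let $p\ge10$. For a dense set of potentials of period $p$, the matrix $H_v(k)$ has simple spectrum for every $k\in\T_*^2$.
\end{lem}

\begin{proof}
Let $M(k)=H_0(k)$. We claim that
\begin{equation}\label{four}
\dim Z(M(k))\le N-4\qquad\text{if }\ \sin(k_1+k_2)\sin(k_1-k_2)\ne0 .
\end{equation}
The remaining $k$ form a set of dimension one. So \eqref{four} and Lemma \ref{codim} show that $\{(w,k):w\in Z(M(k))\}$ has dimension at most $N-2$. A potential with a band crossing is such a $w$ plus a constant. These potentials therefore form a set of dimension at most $N-1$, and the lemma follows.

Fix $k$ as in \eqref{four}. For distinct sites $a,b,c$ put $T_{abc}(w)=G_{ab}G_{bc}G_{ca}$. A Hermitian $3\times3$ matrix has a real cyclic product of off-diagonal entries if and only if it is conjugate to a real matrix by a diagonal unitary. This property passes to the inverse, and it holds for matrices of rank at most one. Hence, if \eqref{four} fails, there are $a,b,c$ with $\im T_{abc}\equiv0$. Since $p\ge10$, we can choose a site $x$ each of whose coordinates differs by at least $2$, modulo $p$, from the corresponding coordinates of $a$, $b$ and $c$.

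We first show that $\im T_{abx}\not\equiv0$. Translate so that $x=0$ and $a,b\in[2,p-2]^2$. After reflecting one axis and exchanging $a$ and $b$ if necessary, we have $a\le b$ in both coordinates. Consider a monotone lattice path which starts with
$$(0,0),\ (1,0),\ (1,1),\ (2,1),\ (2,2),$$
passes through $a$ and $b$, and ends with
$$(p-2,p-2),\ (p-1,p-2),\ (p-1,p-1),\ (p,p-1),\ (p,p).$$
On the torus it is a cycle $\Gamma$ without chords. The product of the hopping entries around $\Gamma$ is one of the numbers $e^{i(\pm k_1\pm k_2)}$, so it is not real. Let $w\to\infty$ outside $\Gamma$, and take $w$ large on $\Gamma$. The off-diagonal entries of the Schur complement onto $\{a,b,x\}$ become nonzero real multiples of the hopping products along the three arcs. Their cyclic product is not real, so $\im T_{abx}\not\equiv0$. The same argument applies to $T_{bcx}$ and $T_{cax}$.

Choose $w$ at which none of $T_{abx},T_{bcx},T_{cax}$ is real. Changing $w_x$ by $t$ replaces $G_{ab}$ by $G_{ab}-\tau G_{ax}G_{xb}$, where $\tau=t/(1+tG_{xx})$ is real. Since $\im T_{abc}\equiv0$, the polynomial
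$$(G_{ab}-\tau G_{ax}G_{xb})(G_{bc}-\tau G_{bx}G_{xc})(G_{ca}-\tau G_{cx}G_{xa})$$
in $\tau$ has real coefficients. Its degree is three, so it has a real root $\tau$. If, say, the first factor vanishes there, then $T_{abx}=\tau|G_{ax}G_{bx}|^2$ is real. This contradiction proves \eqref{four}.
\end{proof}

\subsection{A calculus with two scales}

Let $h=1/L$ with $L$ a positive integer, and put $y(m)=(hm_1,h^2m_2)$. For a smooth matrix function $b(k,y)=\sum_\ell b_\ell(y)e^{i\ell\cdot k}$ define
$$(\Op(b)\psi)(m)=\sum_{\ell\in\Z^2}b_\ell(y(m))\,\psi(m+\ell).$$
Formal power series in $h$ with smooth coefficients form an associative algebra under
\begin{equation}\label{star}
b\#c=\sum_{\gamma\in\Z_{\ge0}^2}\frac{h^{\gamma_1+2\gamma_2}}{\gamma!}\,\big((-i\partial_k)^\gamma b\big)\,\big(\partial_y^\gamma c\big).
\end{equation}
Brackets denote commutators for $\#$. We have
\begin{equation}\label{vel}
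i[b,y_1]=h\,\partial_{k_1}b,\qquad i[b,y_2]=h^2\,\partial_{k_2}b,
\end{equation}
and for scalar series
\begin{equation}\label{pb}
\tfrac ih[b,c]=\partial_{k_1}b\,\partial_{y_1}c-\partial_{y_1}b\,\partial_{k_1}c+O(h).
\end{equation}

Let $\mathcal S$ be the subalgebra of series that are $\Z^2$-periodic in $y$. Their truncations act on the finite-dimensional Bloch spaces
$$\mathcal B_\kappa=\{\psi:\ \psi(m+Le_1)=e^{i\kappa_1}\psi(m),\ \ \psi(m+L^2e_2)=e^{i\kappa_2}\psi(m)\}.$$
On these spaces $\|\Op(b)\|\le\sum_\ell\sup_y\|b_\ell(y)\|$. By Taylor's formula, for $b,c\in\mathcal S$ and every $K$,
\begin{equation}\label{comp}
\Op(b)\Op(c)=\Op(b\#c)+O(h^K)
\end{equation}
uniformly in $\kappa$, when all the series are truncated at order $K$. The error is controlled by finitely many derivatives of finitely many coefficients.

\subsection{The velocity vanishes to all orders}

Fix $u\in C^\infty(\T)$ with $|u|\le1/2$ and $u(t)=t$ for $|t|\le1/4$. Let $a>0$. Assume that $4\pi/p\le a/100$ and that $H_v(k)$ has simple spectrum for every $k$. Put
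$$U(y)=a\,u(y_1)+8a\,u(y_2),\qquad \HH=H_v(k)+U(y).$$
Then $\Op(\HH)$ is an operator of the form \eqref{H}, with a periodic potential.

\begin{prop}\label{coh}
For $E\in\R$ and $i=1,2$, there are $s,t\in\mathcal S$ such that
$$[\HH,y_i]=(\HH-E)\#s+t\#(\HH-E).$$
Each derivative of each coefficient of $s$ and $t$ is bounded uniformly for $E$ in a compact set.
\end{prop}

\begin{proof}
For $b\in\mathcal S$ let $\mathcal N(b)=(b-E)\#\mathcal S+\mathcal S\#(b-E)$. This space contains $[b,c]$ for every $c\in\mathcal S$.

\emph{Step 1: reduction to one band.} The $j$-th eigenspace of $H_v(k)$ forms a smooth line bundle over $\T_*^2$. The map $k\mapsto-k$ preserves orientation and pulls this bundle back to its complex conjugate. So its Chern number is zero and it is trivial (compare \cite{Pan}). Hence a smooth periodic unitary $g_0(k)$ diagonalizes $H_v(k)$.

Suppose that $g^{-1}\#\HH\#g$ is diagonal up to a term $h^r\rho+O(h^{r+1})$, where $r\ge1$. Replacing $g$ by $g\#(1+h^rs)$ adds to $\rho$ the matrix with entries $(E_j-E_l)s_{jl}$. As the $E_j$ are distinct, this can remove the off-diagonal part of $\rho$. Starting from $g_0$, we obtain an invertible $g\in\mathcal S$ with
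$$g^{-1}\#\HH\#g=\Lambda=\diag(\lambda_1,\dots,\lambda_N),\qquad\lambda_j=E_j(k)+U(y)+O(h).$$
Now $g^{-1}\#y_i\#g-y_i\in\mathcal S$, and conjugation by $g$ carries $\mathcal N(\Lambda)$ onto $\mathcal N(\HH)$. So it suffices to prove $[\lambda,y_i]\in\mathcal N(\lambda)$ for each scalar series $\lambda=\lambda_j$.

\emph{Step 2: the direction $y_2$.} Let $D=[1/8,1/4]$ if $E_j(0)\ge E$, and $D=[-1/4,-1/8]$ otherwise. By \eqref{width},
$$|E_j(k)+U(y)-E|\ge a-a/2-a/100\qquad\text{for }y_2\in D.$$
Choose a smooth $\chi$ such that $\chi(t+1)=\chi(t)+1$ and $\chi'$ is supported in the interior of $D+\Z$. The periodic series $[\lambda,\chi(y_2)]$ is supported where $y_2\in D+\Z$. So it can be divided by $\lambda-E$, order by order and with uniform bounds. Since $y_2-\chi(y_2)\in\mathcal S$, we get $[\lambda,y_2]\in\mathcal N(\lambda)$.

\emph{Step 3: the direction $y_1$.} We construct a series $X$, independent of $E$, with $X-y_1\in\mathcal S$ and $[\lambda,X]=0$. This gives $[\lambda,y_1]=[\lambda,y_1-X]\in\mathcal N(\lambda)$.

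We work with scalar series that are periodic in $k$ and $y_2$, but not necessarily in $y_1\in\R$. Let $\tilde\lambda$ be obtained from $\lambda$ by replacing $a\,u(y_1)$ with $ay_1$ in the leading term. The two series agree for $|y_1|\le1/4$. For any series $\phi$, the map $\delta_\phi=\frac ih[\phi,\cdot\,]$ is a derivation.

Let $\bar E(k_2)$ be the mean of $E_j$ over $k_1$, and put $\xi=(E_j-\bar E)/a$. Then $|\xi|\le1/100$. Choose a periodic $\phi(k)$ with $\partial_{k_1}\phi=-\xi$. By \eqref{star}, $\delta_\phi=-\xi\partial_{y_1}+\delta'$, where $\delta'=O(h)$ is a series of differential operators in $y$ whose coefficients depend only on $k$. All these operators commute. So $e^{t\delta_\phi}$ is well defined: it is $e^{t\delta'}$ followed by the substitution $y_1\mapsto y_1-t\xi(k)$.

The map $e^{t\delta_\phi}$ is an automorphism, because $e^{t\delta_\phi}(b\#c)$ and $e^{t\delta_\phi}b\,\#\,e^{t\delta_\phi}c$ solve the same equation $\partial_tF=\delta_\phi F$ with the same initial value. For $\Phi_0=e^{\delta_\phi}$ we find
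$$\Phi_0\tilde\lambda=ay_1+\bar E(k_2)+8a\,u(y_2)+O(h).$$
This leading term does not depend on $k_1$.

Suppose that a series with this leading term is independent of $k_1$ up to a term $h^r\rho+O(h^{r+1})$, where $r\ge1$. Choose $s$, periodic in $k_1$, such that $\rho+a\partial_{k_1}s$ is the mean of $\rho$ over $k_1$. By \eqref{pb}, the automorphism $\exp\delta_{h^rs}=1+O(h^r)$ replaces $\rho$ by this mean. The composition of these automorphisms over all $r$ converges as a formal series to an automorphism $\Phi_1$. Its coefficients, and those of its inverse, are differential operators, and both maps fix constants. By construction, $\Phi_1\Phi_0\tilde\lambda$ is independent of $k_1$. So it commutes with every function of $y_1$.

Let $\chi$ be smooth, with $\chi(t)=0$ for $t\le-1/10$ and $\chi(t)=1$ for $t\ge1/10$. Put $X_0=\Phi_0^{-1}\Phi_1^{-1}\chi(y_1)$. Then $[\tilde\lambda,X_0]=0$. Since $|\xi|\le1/100$, we have $X_0=0$ for $y_1\le-1/8$ and $X_0=1$ for $y_1\ge1/8$. It follows that $[\lambda,X_0]=0$ everywhere. Define $X=X_0$ for $|y_1|\le1/2$, and extend it by $X(y_1+1)=X(y_1)+1$.
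\end{proof}

\begin{proof}[Proof of Theorem \ref{per}]
Put $a=\eps/10$. Choose a period $p\ge10$ of $v$ with $4\pi/p\le a/100$. By Lemma \ref{simple}, after changing $v$ by at most $\eps/2$ we may assume that all the bands are simple. Since $\|U\|\le\eps/2$, it suffices to show that $|\sigma(\Op(\HH))|\to0$ as $L\to\infty$.

Conjugate the restriction of $\Op(\HH)$ to $\mathcal B_\kappa$ by the multiplier $e^{i\kappa\cdot y(m)}$. The result acts on $\mathcal B_0$ and has symbol $H_v(k_1+h\kappa_1,k_2+h^2\kappa_2)+U(y)$. Along any line parallel to the $\kappa_i$-axis its eigenvalues split into analytic branches \cite{K}. By \eqref{vel}, the derivative of a branch at a point where it has the value $E$ is
$$\langle\psi,\Op(i[\HH,y_i])\psi\rangle,$$
where $\psi\in\mathcal B_\kappa$ is a unit eigenvector of $\Op(\HH)$ with eigenvalue $E$.

Apply Proposition \ref{coh} and \eqref{comp} with $K=4$. Since $\Op(\HH)$ is self-adjoint and $(\Op(\HH)-E)\psi=0$, this derivative is $O(L^{-4})$, uniformly over all branches. There are $NL^3$ bands, each of length $O(L^{-4})$. So the spectrum has measure $O(L^{-1})$.
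\end{proof}

\section{Opening a gap along an interface}\label{s4}

\begin{prop}\label{wall}
Let $v$ be periodic in $n_2$, and equal to periodic potentials $A^\pm$ for $\pm n_1$ large. Let $J$ be an open interval disjoint from $\sigma(H_{A^+})\cup\sigma(H_{A^-})$, and let $\eps>0$. Then there is $w$, periodic in $n_2$ and supported in a vertical strip, such that $\|w\|<\eps$ and $J\not\subset\sigma(H_{v+w})$.
\end{prop}

\begin{proof}
Consider any $w$ with $\|w\|<\eps$ that is supported in a vertical strip and periodic in $n_2$. Let $P$ be a period of $v+w$ in $n_2$. Let $H(k)$ be $H_{v+w}$ acting on the functions with $\psi(n+Pe_2)=e^{ik}\psi(n)$ that are square-summable over a period.

The essential spectrum of $H(k)$ does not meet $J$. Locally its eigenvalues in $J$ are given by finitely many analytic branches, with analytic orthonormal eigenvectors \cite{K}. Call $E\in J$ \emph{regular} if it is not a critical value of any branch. Regular energies are dense in $J$. For regular $E$ the number
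$$\mathfrak n=\sum_{k\in\R/2\pi\Z}\dim\ker(H(k)-E)$$
is finite. Choose $w$, $P$ and a regular $E$ for which $\mathfrak n$ is minimal. If $\mathfrak n=0$, then $E\notin\sigma(H_{v+w})$ and we are done. We assume $\mathfrak n>0$ and derive a contradiction.

\emph{Step 1: the residue.} List the points at which a branch equals $E$ as $k_1,\dots,k_{\mathfrak n}$, with multiplicity. Let $c_j\ne0$ be the slopes of the branches and $\psi_j$ their unit eigenvectors. The kernel of $(H(k)-E)^{-1}$, regarded as a function of $x,y\in\Z^2$, has the form
\begin{equation}\label{cot}
G(x,y;k)=\sum_j\frac{\psi_j(x)\overline{\psi_j(y)}}{2c_j}\cot\frac{k-k_j}2+G^0(x,y;k),
\end{equation}
where $G^0$ is periodic in $k$ and analytic near the real axis.

The sum of the residues is the Hermitian kernel
$$R(x,y)=\sum_j\psi_j(x)\overline{\psi_j(y)}/c_j .$$
It is nonzero, because the $\psi_j$ are linearly independent functions on $\Z^2$. The potential is real, so $\overline{G(x,y;k)}=G(x,y;-k)$ for real $k$, and therefore $\bar R=-R$. Hence $R$ vanishes on the diagonal, and there are sites $x\ne y$ with $R(x,y)=i\rho$, where $\rho\in\R\setminus\{0\}$. From now on all kernels are restricted to $\{x,y\}$ and regarded as $2\times2$ matrices.

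\emph{Step 2: the perturbation.} Let $M\to\infty$ along a sequence for which $Mk_j\to0$ modulo $2\pi$ for all $j$. For the period $MP$ and the quasi-momentum $\kappa$, the resolvent kernel is the average $G_M(\kappa)$ of $G(k)$ over the $M$ solutions of $Mk=\kappa$ modulo $2\pi$. The corresponding average of $\cot\frac{k-k_j}2$ is $\cot\frac{\kappa-Mk_j}2$. So by \eqref{cot},
$$G_M(\kappa)\longrightarrow\tfrac12R\cot\tfrac\kappa2+G_*$$
locally uniformly on $\{|\im\kappa|\le1\}\setminus2\pi\Z$, where $G_*$ is the mean of $G^0$.

Let $w'$ be the sum of $w$ and the $MP$-periodic extension, in $n_2$, of $\eta(\delta_x-\delta_y)$. With $\varsigma=\diag(1,-1)$, put
$$D_M(\kappa)=\det\big(1+\eta\,\varsigma\,G_M(\kappa)\big).$$
In the variable $\zeta=\frac\eta2\cot\frac\kappa2$, the limit of $D_M$ is $\det(1+\zeta\varsigma R+\eta\varsigma G_*)$. As $\eta\to0$, this polynomial in $\zeta$ tends to $1+\rho^2\zeta^2$. So for small $\eta>0$ it has two non-real roots. They correspond to non-real values of $\kappa$ of order $\eta$. Fix a small $\eta$, and then a large $M$ in our sequence, so that:
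\begin{enumerate}
\item[(a)] $\|w'\|<\eps$;
\item[(b)] $|D_M-1|<1/2$ on the lines $\im\kappa=\pm1$;
\item[(c)] $D_M$ has at least two non-real zeros with $|\im\kappa|<1$.
\end{enumerate}
Here (c) follows from Hurwitz's theorem.

\emph{Step 3: counting zeros.} Let $S$ be a vertical strip of at least two columns that contains $x$ and $y$. For real $k$, the operator $H(k)+i1_S-E$ is invertible. Indeed, it is Fredholm of index zero. An element of its kernel vanishes on $S$, and the difference equation then forces it to vanish everywhere. So
$$d(k)=\det\big[(H(k)-E)(H(k)+i1_S-E)^{-1}\big]$$
is analytic near the real axis. Its real zeros are the $k_j$, counted with multiplicity. The same determinant for the period $MP$ is $d_M(\kappa)=\prod_{Mk=\kappa}d(k)$. For large $M$ it has exactly $\mathfrak n$ zeros modulo $2\pi$ in the strip $|\im\kappa|\le1$.

Now replace $w$ by $w'$ in the first factor only. The determinant becomes the analytic function $F=D_Md_M$. By (b) and Rouch\'e's theorem, $F$ has $\mathfrak n$ zeros modulo $2\pi$ in the strip. By (c), at most $\mathfrak n-2$ of them are real. This bound persists for nearby energies $E'$, since $F$ depends continuously on the energy.

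Finally, the dimension of the $E'$-eigenspace of the $\kappa$-fibre of $H_{v+w'}$ is at most the order of vanishing of $F$ at $\kappa$. Choosing $E'$ regular for $w'$ contradicts the minimality of $\mathfrak n$.
\end{proof}

\section{Gaps for step functions}\label{s5}

We prove Theorem \ref{step}. Distances in $\Z^2$ are measured in the maximum norm.

\subsection{Finitely many building blocks}

Choose a rational $\alpha^0\in\mathcal U$ whose components generate a subgroup of $\T$ of order $Q$, with $Q$ so large that $f$ varies by at most $\eps$ over distance $2/Q$. By Theorem \ref{per} there is a periodic $A$ with
$$|A(n)-f(n\cdot\alpha^0)|\le\eps\quad\text{for all }n,\qquad I\not\subset\sigma(H_A).$$
Let $\mathcal A$ be the finite set of translates of $A$. For $A',A''\in\mathcal A$, the \emph{vertical interface} is the potential equal to $A'$ for $n_1<0$ and to $A''$ for $n_1\ge0$. Horizontal interfaces are defined likewise.

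Apply Proposition \ref{wall} to these finitely many interfaces one after another, shrinking the interval each time. We obtain an open interval $J\subset I$, and for each interface a \emph{correction} of norm less than $\eps$, such that $J$ misses the spectrum of $H_A$ and of every corrected interface. Each correction is periodic along its interface and is supported within a bounded distance of it.

\subsection{An equivariant tiling}

Let $R$ be a large integer, and choose an irrational $\alpha\in\mathcal U$ with $|\alpha-\alpha^0|\le1/(6RQ)$. Choose a locally constant $t:X_\alpha\to\Z^2$ such that $t(x)\cdot\alpha^0$ is within $1/Q$ of $\pi x$. Then
\begin{equation}\label{close}
|f(\pi T^nx)-A(n+t(x))|\le2\eps\qquad\text{for }|n|\le3R .
\end{equation}

We tile the plane by a variant of the marker construction of Gao and Jackson \cite{GJ}. Since the action is free, $X_\alpha$ has a finite clopen partition $Y_1,Y_2,\dots$ with $T^nY_i\cap Y_i=\emptyset$ for $0<|n|\le20R$. Put
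$$M_i=Y_i\setminus\bigcup_{j<i}\ \bigcup_{|n|\le R}T^nM_j .$$
Given $x$, call $m\in\Z^2$ a \emph{marker of colour $i$} if $T^mx\in M_i$. Every site is within distance $R$ of a marker. Distinct markers are more than $R$ apart, and those of the same colour are more than $20R$ apart.

In order of increasing colour, surround each marker $m$ by a rectangle whose sides lie on half-integer coordinate lines, at distance between $2R$ and $3R$ from $m$. Place each side as close to $m$ as possible, subject to the following condition: its line is at distance at least $10^{-4}R$ from the lines of all parallel sides already chosen for markers within $10R$ of $m$. At most $2\cdot21^2$ lines have to be avoided, so this is possible for large $R$.

The \emph{tile} of $m$ is its rectangle with the rectangles of lower colour removed. The tiles partition $\Z^2$. The sides of the rectangles cut one another into \emph{edges}, whose endpoints we call \emph{vertices}. Along an edge, the tile on each side does not change. By construction:
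\begin{itemize}
\item[$(*)$] within any square of side $10^{-5}R$, all the edges lie on at most one vertical line and one horizontal line.
\end{itemize}

\subsection{Proof of Theorem \ref{step}}

On the tile of $m$ place the potential $A(n-m+t(T^mx))$, which belongs to $\mathcal A$.

Consider a vertical edge with lower endpoint $e-(\frac12,\frac12)$, where $e\in\Z^2$. The tiles on its two sides carry the potentials $A'(\cdot-e)$ and $A''(\cdot-e)$ for some $A',A''\in\mathcal A$. Add the correction of this interface, translated by $e$ and restricted to the rows that meet the edge. Treat horizontal edges in the same way, and call the resulting potential $v_x$.

The construction commutes with translations, and $v_x(0)$ is a locally constant function of $x$. So $v_x(n)=g(T^nx)$ for an $\alpha$-step function $g$. By $(*)$, for large $R$ each site receives at most one vertical and one horizontal correction. Together with \eqref{close}, this gives $\|g-f\|\le4\eps$.

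Now let $R\to\infty$, choosing $\alpha$ and $x$ for each $R$. By $(*)$, every local limit of the potentials $v_x$ is a translate of one of the following:
\begin{enumerate}
\item[(i)] the potential $A$;
\item[(ii)] a corrected interface;
\item[(iii)] a vertex potential.
\end{enumerate}
A vertex potential consists of elements of $\mathcal A$ on the four quadrants, together with corrections along those of the four half-axes that carry an edge. The corrections are periodic, so there are only finitely many vertex potentials. Every pointwise limit of translates of a vertex potential, taken along sites tending to infinity, is of type (i) or (ii).

For a bounded potential on $\Z^2$, the essential spectrum is the union of the spectra of these limits at infinity \cite{RRS}. So each vertex potential has only isolated eigenvalues in $J$. Choose $E\in J$ different from all of them. Then $E$ is outside the spectrum of every local limit. By Lemma \ref{limit}, $E\notin\sigma(H_{v_x})=\Sigma(\alpha,g)$ for large $R$. \qed

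\section{Gaps for continuous functions}\label{s6}

We prove Theorem \ref{smooth}. Let $0^\pm\in X_\alpha$ be the right and left copies of $0$. Put
$$v^\pm(n)=g(T^n0^\pm),\qquad H^\pm=H_{v^\pm},\qquad w^*=v^+-v^-.$$
Since $\alpha$ is irrational, $n\mapsto n\cdot\alpha$ is injective. So $w^*$ has finite support, and $\|w^*\|\le2\eps$. Fix a ball $B=\{|n|_1\le K\}$, with $K\ge1$, that contains this support.

Let $H'$ be the restriction of $H^-$ to $\ell^2(\Z^2\setminus B)$. Its spectrum is discrete outside $\Sigma(\alpha,g)$. So we can choose $E\in I$ outside both $\Sigma(\alpha,g)$ and $\sigma(H')$. Let $M(z)$ be the Schur complement of $H^--z$ onto $B$, and put $M=M(E)$. This is a real symmetric matrix. For $w\in\R^B$,
\begin{equation}\label{inv}
E\notin\sigma(H_{v^-+w})\iff M+\diag w\ \text{ is invertible}.
\end{equation}
In particular, $M$ and $M+\diag w^*$ are invertible.

\subsection{The spectral shift vanishes}

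\begin{lem}\label{index}
The matrices $M$ and $M+\diag w^*$ have the same number of negative eigenvalues.
\end{lem}

\begin{proof}
For $l\ge1$ and $x\in X_\alpha$, let $\rho_l(x)$ be the diagonal entry at the origin of the $l$-th power of the operator with potential $g(T^nx)$. This is an $\alpha$-step function. The jumps of a step function on the circle add up to zero, so
$$\Tr\big((H^+)^l-(H^-)^l\big)=\sum_{n\in\Z^2}\big(\rho_l(T^n0^+)-\rho_l(T^n0^-)\big)=0 .$$
For large $|z|$ it follows that
\begin{align*}
\log\frac{\det(M(z)+\diag w^*)}{\det M(z)}&=\log\det\big(1+w^*(H^--z)^{-1}\big)\\
&=-\sum_{l\ge1}\frac{\Tr\big((H^+)^l-(H^-)^l\big)}{l\,z^l}=0 .
\end{align*}
So the two determinants coincide for all $z$ with $\im z>0$.

For such $z$, both $M(z)$ and $M(z)+\diag w^*$ have negative definite imaginary part. For each of them, add up the arguments of the eigenvalues, taken in $(-\pi,0)$. The difference of the two sums is continuous in $z$, lies in $2\pi\Z$, and tends to $0$ as $z\to i\infty$. It therefore vanishes. As $z\to E$, each sum tends to $-\pi$ times the corresponding number of negative eigenvalues.
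\end{proof}

\subsection{A path along which the gap stays open}

\begin{lem}\label{path}
There is a continuous path of potentials $u_s$, $s\in[0,1]$, with $u_0=v^-$ and $u_1=v^+$, such that for every $s$
$$u_s=v^-\text{ outside }B,\qquad\|u_s-v^-\|\le6\eps,\qquad E\notin\sigma(H_{u_s}).$$
\end{lem}

\begin{proof}
If two sites of $B$ are adjacent and one of them satisfies $|n|_1<K$, then the corresponding entry of $M$ equals $1$. These pairs connect $B$, so Lemma \ref{codim} applies to $M$. Consequently the set of $w\in\R^B$ for which $M+\diag w$ has a multiple eigenvalue, namely $Z(M)+\R1_B$, has codimension at least two.

Let $\mu_1(w)\le\mu_2(w)\le\cdots$ be the eigenvalues of $M+\diag w$, with the conventions $\mu_0=-\infty$ and $\mu_{|B|+1}=+\infty$. By Lemma \ref{index} there is $r$ such that $\mu_r(w)<0<\mu_{r+1}(w)$ both at $w=0$ and at $w=w^*$.

The closed semi-algebraic set $\{\mu_r=\mu_{r+1}\}$ has codimension at least two. So it does not disconnect the cube $\{\|w\|<3\eps\}$. Join $0$ to $w^*$ inside this cube by a path $w_s$ along which $\mu_r<\mu_{r+1}$.

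By the min-max principle, $\mu_r(w_s)<3\eps$ and $\mu_{r+1}(w_s)>-3\eps$. Hence the open interval
$$\big(\mu_r(w_s),\mu_{r+1}(w_s)\big)\cap(-3\eps,3\eps)$$
is nonempty. Its endpoints depend continuously on $s$, and it contains $0$ for $s=0$ and $s=1$. Choose a point $t(s)$ in it continuously, with $t(0)=t(1)=0$. By \eqref{inv}, the path $u_s=v^-+w_s-t(s)1_B$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{smooth}}

For small $\delta>0$, the arcs $[n\cdot\alpha-\delta,\,n\cdot\alpha+\delta]$ with $n\in B$ are disjoint. Their midpoints include all the jumps of $g$. Define
$$f_\delta\big(n\cdot\alpha+(2s-1)\delta\big)=u_s(n)\qquad(n\in B,\ s\in[0,1]),$$
and let $f_\delta=g$ outside these arcs. Since $u_0(n)$ and $u_1(n)$ are the left and right limits of $g$ at $n\cdot\alpha$, the function $f_\delta$ is continuous. For small $\delta$ it satisfies $\|f_\delta-f\|\le8\eps$.

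Let $\delta_j\to0$, and consider a pointwise limit of the potentials $f_{\delta_j}(\theta_j+n\cdot\alpha)$ with arbitrary $\theta_j$. After passing to a subsequence, one of two cases occurs.

\emph{Case 1: for some fixed $m\in\Z^2$, we have $\theta_j+m\cdot\alpha\in[-\delta_j,\delta_j]$ for all $j$.} After translating by $m$, we may write $\theta_j=(2s_j-1)\delta_j$ and assume that $s_j\to s$. For $n\in B$ the potential at $n$ equals $u_{s_j}(n)$. For fixed $n\notin B$, the point $n\cdot\alpha$ is not the midpoint of any of the arcs, so the potential at $n$ equals $v^-(n)$ for large $j$. Thus the limit is $u_s$.

\emph{Case 2: for every $m$, we have $\theta_j+m\cdot\alpha\notin[-\delta_j,\delta_j]$ for all large $j$.} Then for every $n$, the point $\theta_j+n\cdot\alpha$ eventually lies outside all the arcs. Lift $\theta_j$ to $x_j\in X_\alpha$ and pass to a subsequence with $x_j\to x$. The limit potential is $g(T^nx)$.

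In both cases $E$ lies outside the spectrum of the limit. By Lemma \ref{limit}, $E\notin\Sigma(\alpha,f_\delta)$ for small $\delta$, and we take $\tilde f=f_\delta$. \qed

\end{document}
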